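# Quasi-periodic standing wave solutions of three-dimensional gravity water waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct small amplitude, smooth, time *quasi-periodic* standing waves, with any number of frequencies, for a 3-dimensional perfect fluid under gravity in a rectangular tank with flat bottom. The tank is fixed. The squares of its sides are incommensurable, and its depth is small, in terms of the excited modes, and lies outside a countable set. The solutions exist for a set of amplitudes of asymptotically full Lebesgue measure.

## 1. Introduction and main result

This paper shows that a rectangular tank of perfect, incompressible, irrotational fluid, subject to gravity alone, supports standing waves which are quasi-periodic in time. The fluid fills the region
$$\{(x,y):\ x\in[0,l_1]\times[0,l_2],\ -h<y<h\,\eta(t,x)\}.$$
The elevation $\eta$ is measured in units of the depth $h$, and the unit of time is chosen so that $gh=1$. After reflection in the walls, the unknowns are functions on $\mathbb T^2:=\mathbb R^2/(2l_1\mathbb Z\times2l_2\mathbb Z)$ which are *even*, meaning even in both $x_1$ and $x_2$.

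Let $\Phi$ be the harmonic velocity potential, with $\partial_y\Phi=0$ at the bottom and trace $\psi$ at the surface. The Dirichlet–Neumann operator is
$$G(\eta)\psi:=h^{-1}\big(\partial_y\Phi-h\nabla\eta\cdot\nabla_x\Phi\big)\big|_{y=h\eta}.$$
The equations of motion, in the form of Zakharov [Za] and Craig–Sulem [CS], are
$$\partial_t\eta=G(\eta)\psi,\qquad \partial_t\psi=-\eta-\tfrac12|\nabla\psi|^2+\frac{h^2\,(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+h^2|\nabla\eta|^2)}.\tag{1.1}$$
As usual $\eta$ has zero mean, and the second equation is understood up to a function of time. For $u=(\eta,\psi)$ this is the Hamiltonian system
$$\partial_tu=J\nabla H_{ww}(u),\qquad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad H_{ww}=\tfrac12(\eta,\eta)+\tfrac12(\psi,G(\eta)\psi).$$
A *standing wave* is an even solution with $\eta$ even and $\psi$ odd in time.

Standing waves pose a small divisor problem. For a 2-dimensional fluid, periodic ones were constructed by Plotnikov–Toland [PT], by Iooss–Plotnikov–Toland [IPT] and, with surface tension, by Alazard–Baldi [AB]. Quasi-periodic ones were obtained by Berti–Montalto [BM] with surface tension, and by Baldi–Berti–Haus–Montalto [BBHM] without it. For quasi-periodic traveling waves see [BFM], [FG].

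For a 3-dimensional fluid, standing waves were expanded formally by Verma–Keller [VK] and computed by Rycroft–Wilkening [RW]. Steady traveling waves were constructed by Craig–Nicholls [CN] and Iooss–Plotnikov [IP].

The closest result to ours is that of Feola–Montalto–Terracina [FMT]. They find, for most depths, quasi-periodic *traveling* waves $U(\omega t-\mathtt Vx)$ whose wave vectors have distinct lengths. Their proof uses conservation of momentum to reduce the linearized equations to constant coefficients. Standing waves do not have this form, and their linearized equations keep variable coefficients at the highest order. To our knowledge, no quasi-periodic standing wave was known in three dimensions.

We now state the result. Let $\Gamma:=\frac\pi{l_1}\mathbb Z\times\frac\pi{l_2}\mathbb Z$ and $\Gamma^+:=\Gamma\cap[0,\infty)^2$. For $j\in\Gamma^+$ put $[j]:=\{(\pm j_1,\pm j_2)\}$ and $c_j:=(\#[j])^{-1/2}$. The functions
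$$e_j:=c_j\sum_{j'\in[j]}e^{ij'\cdot x}$$
are multiples of $\cos(j_1x_1)\cos(j_2x_2)$ and form an orthonormal basis of the even functions. They diagonalize $G_0:=G(0)$:
$$G_0e_j=\lambda_j^2e_j,\qquad \lambda_j=\lambda(|j|),\qquad \lambda(r):=\sqrt{h^{-1}r\tanh(hr)}.$$

Fix distinct *tangential sites* $\mathbb S=\{k_1,\dots,k_\nu\}\subset\Gamma^+\setminus\{0\}$, with $\nu\ge2$, and set
$$\bar\omega:=(\lambda_{k_i})_{i=1}^\nu,\qquad U_i(\varphi,x):=\big(\cos\varphi_i,\ -\bar\omega_i^{-1}\sin\varphi_i\big)\,e_{k_i}(x).$$
The sums $\sum_i a_iU_i(\bar\omega t,x)$ are standing waves of the system linearized at rest.

**Theorem 1.1 (KAM for three-dimensional standing waves).** *Let $l_1^2/l_2^2$ be irrational. There is a countable set $\mathcal N\subset(0,\infty)$ and, for every finite set $\mathbb S$ of tangential sites, a number $h_0>0$ with the following property.*

*Let $h\in(0,h_0)\setminus\mathcal N$. There is an invertible $\nu\times\nu$ matrix $A$ such that, for every closed box $\mathcal O\subset(0,\infty)^\nu$, every $s_0\in\mathbb N$ and all small $\varepsilon>0$, there is a compact set*
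$$\mathcal C_\varepsilon\subset\mathcal O,\qquad|\mathcal O\setminus\mathcal C_\varepsilon|\le C\varepsilon^c,$$
*on which the following holds. For each $\xi\in\mathcal C_\varepsilon$ the vector $\omega=\bar\omega+\varepsilon^2A\xi$ is diophantine, and (1.1) has a standing wave solution $u(\omega t,x)$ with $u\in C^\infty(\mathbb T^\nu\times\mathbb T^2,\mathbb R^2)$ and*
$$\Big\|u-\varepsilon\sum_{i=1}^\nu\sqrt{\xi_i}\,U_i\Big\|_{H^{s_0}}\le C\varepsilon^2 .$$
*The constants $C,c>0$ do not depend on $\varepsilon$.*

We add three remarks on the statement.

1. The equation is fixed, and the only parameters are the amplitudes. The number and position of the sites are arbitrary. The solutions depend on both $x_1$ and $x_2$ unless all the sites lie on one coordinate axis.
2. The threshold $h_0$ depends on $\mathbb S$. Smallness of $h$ is used only to obtain the invertibility of $A$ and inequality (3.5). We do not treat deep tanks.
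3. We never diagonalize the linearized equations, and we do not prove linear stability.

### 1.1 Ideas of proof

1. *Reduction in decreasing orders.* The idea we take from [BM] is to conjugate the linearized operator, up to a smoothing remainder, by changes of variables, block-decoupling steps and the flow of a pseudo-PDE of order $1/2$. Since the dispersion is sublinear, such flows remove the dependence on time, as in [BBHM], [BGMR], [FMT]. We keep the dependence on $x$. The result is $J\,\omega\cdot\partial_\varphi+\Lambda+R(\varphi)$, with $\Lambda$ self-adjoint and elliptic and $R$ smoothing.

2. *Multiscale analysis.* We have no control on differences of eigenvalues of $\Lambda$, so second order Melnikov conditions are not available. We use instead a multiscale analysis in the spirit of Fröhlich–Spencer [FS], Bourgain [Bo] and Berti–Bolle [BB1]. Because $R$ is smoothing, it involves only the time frequencies and needs no separation of eigenvalues.

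3. *Monotonicity.* As in [BB1], the measure estimates follow from the monotonicity of eigenvalues when $\omega$ moves along a ray. Here $\omega$ is moved by the amplitudes, which also perturb $\Lambda$ at its highest order. We show that in shallow water the first effect has size $h^{-2}$, while the second is $o(h^{-2})$ uniformly over all the normal modes. The proof contains a cancellation familiar from the normal form of KdV [KP].

4. *Approximate inverse.* The tangential directions are split off by a variant of the method of Berti–Bolle [BB2]. This gives an approximate inverse in the sense of Zehnder [Ze].

### 1.2 Notation

Measures on tori are normalized. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for $L^2$ products and norms, and $\|\cdot\|$ also for operator norms. The norm of $H^s(\mathbb T^\nu\times\mathbb T^2)$, $s\in\mathbb N$, is $\|\cdot\|_s$. We write $\partial^\gamma$ for derivatives in $(\varphi,x)$.

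The average in $\varphi$ is $\langle\cdot\rangle_\varphi$, the average in $x$ is $\pi_0$, and $\pi_0^\perp:=1-\pi_0$. We put $\partial_\omega:=\omega\cdot\partial_\varphi$. The operator $\partial_\omega^{-1}$ divides the $\ell$-th Fourier coefficient by $i\omega\cdot\ell$ and annihilates the average. For $\ell\in\mathbb Z^\nu$, $|\ell|$ is the sup norm.

A pair $(\eta,\psi)(\varphi,x)$ is *reversible* if it is even in $x$, with $\eta$ even and $\psi$ odd in $\varphi$. All operators and vector fields commute with the two reflections in $x$.

We call $W(\varphi)$ *symplectic* if $W^*JW=J$. *Conjugation* by $W$ means
$$W^*(J\partial_\omega+\mathcal H)W=J\partial_\omega+W^*\mathcal HW+W^*J(\partial_\omega W).$$
It preserves the symmetry of $\mathcal H$.

Constants implied by $\lesssim$ may depend on the Sobolev index, but never on $\varepsilon$.

## 2. Functional setting

### 2.1 Pseudo-differential operators

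Let $\Psi^m$ be the Fréchet space of scalar or $2\times2$ matrix operators $\mathcal A(\varphi)$ whose symbol $a(\varphi,x,j):=e^{-ij\cdot x}\mathcal A(\varphi)e^{ij\cdot x}$ has finite seminorms
$$\sup\ \langle j\rangle^{|\delta|-m}\,|\partial^\gamma\Delta_j^\delta a|.$$
Here $\Delta_j$ denotes finite differences. On operators, $\partial^\gamma$ acts on the symbol, so that $\partial_x\mathcal A=[\partial_x,\mathcal A]$.

We use the following standard facts [RT].

- Composition $\Psi^m\times\Psi^{m'}\to\Psi^{m+m'}$ and the adjoint are continuous. So is the inclusion of $\Psi^m$ in the families of bounded operators $H^{\kappa+m}_x\to H_x^\kappa$.
- The commutator is continuous into $\Psi^{m+m'-1}$ if one factor is scalar. The same holds if both factors commute with $J$, since they are then complex scalar operators.

Consider a map $\Theta$ between complexified spaces of type $C^\infty$ or $\Psi^m$. It is *equivariant* if it commutes with translations in $(\varphi,x)$. It is *holomorphic* at $Y_0$ if, for each continuous seminorm $q$, there is a seminorm $q'$ such that $\Theta$ is $q$-bounded and complex differentiable on a $q'$-ball about $Y_0$. On a smaller ball, Cauchy's inequalities then give
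$$q\big(d^k\Theta(Y)[Y_1,\dots,Y_k]\big)\le C_k\,q'(Y_1)\cdots q'(Y_k),\tag{2.1}$$
with the same $q'$ for all $k$.

The invertible elements of $\Psi^0$ form an open set, on which inversion is continuous [Be], [Gr]. By Cauchy's formula, $Z\mapsto f(Z)$ is therefore holomorphic at $0\in\Psi^0$ whenever the function $f$ is holomorphic at $0$.

A function or an operator is *trigonometric* if it, or its symbol, is a trigonometric polynomial in $(\varphi,x)$ of degree independent of $j$.

### 2.2 Dirichlet–Neumann operator

Let $X=\mathrm{id}+\beta$ be a diffeomorphism of $\mathbb T^2$, and put $\mathcal J:=\det DX$ and $\zeta:=\eta\circ X$. Define the symmetric operator
$$\mathcal G(\beta,\zeta)\psi:=\mathcal J\cdot\big[G(\eta)(\psi\circ X^{-1})\big]\circ X .$$

**Lemma 2.1.** *The map $(\beta,\zeta)\mapsto\mathcal G\in\Psi^1$ is equivariant and holomorphic at $0$. On a complex $C^1$-ball about $0$, with radius and constant independent of $h\le1$,*
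$$|(\mathcal G\psi,\psi')|\le C\|G_0^{1/2}\psi\|\,\|G_0^{1/2}\psi'\|.\tag{2.2}$$

*Proof.* Map the strip $\mathbb T^2\times[-1,0]$ onto the fluid by
$$(x,z)\mapsto\big(X(x),\,h(z+(1+z)\zeta(x))\big).$$
With $\nabla_h:=(\nabla_x,h^{-1}\partial_z)$ we get $(\mathcal G\psi,\psi')=\int\mathsf A\nabla_h\Phi\cdot\nabla_h\Phi'$. Here $\Phi$ is the variational solution with trace $\psi$, and $\Phi'$ is any extension of $\psi'$.

The matrix $\mathsf A$ is a rational function of $D\beta,\zeta,\nabla\zeta$. It satisfies $|\mathsf A-I|\le1/2$ on a complex $C^1$-ball independent of $h\le1$. The Lax–Milgram lemma gives (2.2). Together with elliptic regularity, it also shows that $\mathcal Ge^{ij\cdot x}\in C^\infty$ is holomorphic in $(\beta,\zeta)$ for each $j$. It remains to bound each seminorm of $\Psi^1$ near $0$.

The characteristic polynomial of $\nabla_h\cdot\mathsf A\nabla_h$ at $z=0$ has roots $\varrho_\pm(x,j)$, homogeneous of degree one in $j$, with $\pm\operatorname{Re}\varrho_\pm\ge c|j|$. We seek an approximate solution
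$$e^{ij\cdot x+z\varrho_+}(1+p_1+\dots+p_n).$$
Each $p_k$ is to be a polynomial in $z$ which vanishes at $z=0$ and satisfies $p_k(x,z/t,tj)=t^{-k}p_k(x,z,j)$. Expanding $\mathsf A$ in $z$ gives equations
$$\big(\partial_z^2+(\varrho_+-\varrho_-)\partial_z\big)p_k=\text{a polynomial determined by }p_1,\dots,p_{k-1},$$
and each has exactly one such solution.

Given $s$, take $n$ large. The errors in the equation and at the bottom are then $O(|j|^{-s})$ in $H^{s+2}$. By elliptic estimates, the symbol of $\mathcal G$ is a finite sum of smooth homogeneous terms of degree at most one, plus a term which is $O(|j|^{-s})$ in $C^s_x$. All constants depend on finitely many derivatives of $\mathsf A$. This bounds every seminorm with $|\gamma|+|\delta|\le s$. The angles $\varphi$ enter as parameters, and their derivatives are controlled by (2.1). ∎

### 2.3 The linearized equations in Lagrangian coordinates

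Let $u(\varphi,x)$ and $\beta(\varphi,x)$ be small and smooth. Define
$$B:=h^2\,\frac{G(\eta)\psi+\nabla\eta\cdot\nabla\psi}{1+h^2|\nabla\eta|^2},\qquad V:=\nabla\psi-B\nabla\eta,\qquad\mathfrak a:=1+\partial_\omega B+V\cdot\nabla B,$$
$$p:=\Big(\frac{\mathcal J}{\mathfrak a\circ X}\Big)^{1/2},\qquad E:=p^{-1}\mathcal G\,p^{-1}-\frac{\partial_\omega^2p}{p},\qquad F_2:=\partial_\omega\beta-V\circ X.\tag{2.3}$$

**Lemma 2.2.** *One has $J\partial_\omega+H_{ww}''(u)=K'+K''$, with both terms symmetric. The term $K''$ is a first order differential operator in $x$ depending linearly on $F_2\circ X^{-1}$. Moreover*
$$W_0^*K'W_0=J\partial_\omega+\operatorname{diag}(1,E),$$
*where $W_0$ is symplectic and is built from multiplications and composition with $X^{-1}$.*

*Proof.* The shape derivative formula $dG(\eta)[\hat\eta]\psi=-G(B\hat\eta)-\operatorname{div}(V\hat\eta)$, see [La], gives
$$H_{ww}''=\begin{pmatrix}1+B\operatorname{div}V+BGB&V\cdot\nabla-BG\\-\operatorname{div}(V\,\cdot)-GB&G\end{pmatrix}.$$
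Conjugation by Alinhac's matrix $\left(\begin{smallmatrix}1&0\\B&1\end{smallmatrix}\right)$ turns the quadratic form of $J\partial_\omega+H_{ww}''$ into
$$\int 2\hat\eta\,(\partial_\omega+V\cdot\nabla)\hat\psi+\mathfrak a\hat\eta^2+\hat\psi\,G\hat\psi .$$
We define $K'$ by replacing $V$, in the first term only, with $(\partial_\omega\beta)\circ X^{-1}=V+F_2\circ X^{-1}$.

The substitution $\hat\eta=(w_1/\mathcal J)\circ X^{-1}$, $\hat\psi=w_2\circ X^{-1}$ is symplectic and yields $J\partial_\omega+\operatorname{diag}(p^{-2},\mathcal G)$. A last conjugation by $\left(\begin{smallmatrix}p&\partial_\omega p\\0&1/p\end{smallmatrix}\right)$ gives the claim. ∎

## 3. Transversality properties in shallow water

Since $l_1^2/l_2^2\notin\mathbb Q$, distinct elements of $\Gamma^+$ have distinct lengths.

**Lemma 3.1 (Non-resonance).** *For $h$ outside a countable set $\mathcal N$, the numbers $\lambda_j$, $j\in\Gamma^+\setminus\{0\}$, are rationally independent.*

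*Proof.* As a function of $h$, $\lambda(r)$ is holomorphic for $|h|<\pi/(2r)$ and unbounded near $i\pi/(2r)$. In a nontrivial finite combination, the term with the largest $r$ therefore cannot be cancelled. So each rational combination is a nonzero analytic function of $h>0$, and has countably many zeros. ∎

From now on $h\notin\mathcal N$. Choose $m_0,\dots,m_\nu>0$ such that these numbers and the $\lambda_j$ together are rationally independent. Let $\Omega$ be the Fourier multiplier with symbol
$$\Omega_0:=m_0,\qquad\Omega_j:=m_i\ \text{ if }|j|=|k_i|,\qquad\Omega_j:=\lambda(|j|)\ \text{ otherwise}.$$

We work with the Hamiltonian
$$H(u):=H_{ww}(\pi_0^\perp u)+\tfrac12(\pi_0\eta)^2+\tfrac12m_0^2(\pi_0\psi)^2 .$$
Its zero mode is a decoupled oscillator. Hence, if
$$F_1:=J\partial_\omega u+\nabla H(u)$$
vanishes, then $\pi_0^\perp u(\omega t)$ solves (1.1). The objects of Section 2.3 are evaluated at $\pi_0^\perp u$. We put $K:=J\partial_\omega+H''(u)$.

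**Lemma 3.2 (Formal solution).** *The equations $F_1=0$, $F_2=0$ have a formal power series solution in $a\in\mathbb R^\nu$,*
$$u=\sum_ia_iU_i+O(|a|^2),\qquad\beta=O(|a|),\qquad\omega_i=\bar\omega_i+\sum_mA_{im}a_m^2+\dots$$
*The coefficients are trigonometric, $u$ is reversible, and $\beta$ is even in $\varphi$ with $\langle\beta\rangle_\varphi=0$. The solution is invariant under each map $(a_i,\varphi_i)\mapsto(-a_i,\varphi_i+\pi)$, and it is independent of $\varphi_i$ when $a_i=0$.*

*Proof.* Let $K_0:=J\partial_{\bar\omega}+H''(0)$. On the coefficients of $(y_1\cos(\ell\cdot\varphi),\,y_2\sin(\ell\cdot\varphi))\,e_j$ it acts by
$$\begin{pmatrix}1&\bar\omega\cdot\ell\\\bar\omega\cdot\ell&\lambda_j^2\end{pmatrix},\tag{3.1}$$
with $m_0$ in place of $\lambda_0$. By non-resonance, its kernel on reversible functions is spanned by the $U_i$.

At order $n$ we must solve
$$K_0u_n+\sum_i\omega_i^{(n-1)}a_i\,J\partial_{\varphi_i}U_i=f_n,$$
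where $f_n$ is known. By the invariance, $(U_i,f_n)$ is $a_i$ times a polynomial in $a_1^2,\dots,a_\nu^2$. Since $(U_i,J\partial_{\varphi_i}U_i)=-1/\bar\omega_i$, this determines $\omega^{(n-1)}$, and then $u_n\perp\ker K_0$.

The function $V\circ X$ is odd in $\varphi$, so $F_2=0$ is also solved order by order. ∎

We shall use Floquet exponents of formal symmetric operators $J\partial_\omega+\mathcal H$. We say that a real polynomial $\sigma$, with constant term $\sigma_0>0$, is the *exponent of the mode $j$* if
$$(J\partial_\omega+\mathcal H+i\sigma J)w=0\quad\text{modulo terms of order }3$$
for a series $w$ with trigonometric coefficients and leading term $w_0=(-i\sigma_0,1)e_j$. Two such solutions satisfy $(\sigma-\sigma')(iJw,w')=0$ to the same order, and $(iJw_0,w_0)\neq0$. So the exponent is unique modulo terms of order 3.

Along the formal solution, the operator $E$ of (2.3) expands as
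$$E=G_0+\sum_ia_i\cos\varphi_i\,E_i'+E''+O(|a|^3),\qquad\langle E''\rangle_\varphi=\sum_ia_i^2E_i'',$$
where $E''$ is the quadratic part.

**Lemma 3.3 (Normal frequency shifts).**

*(i) In the exponential basis, the entries $(j',j)$ of $E_i'$ and $E_i''$ vanish for $|j-j'|>C$ and are bounded by $C(1+\lambda(|j|)^2)$. The constant $C$ is independent of $h\le1$.*

*(ii) For $j\in\Gamma^+\setminus(\mathbb S\cup\{0\})$, the exponent of the mode $j$ of $K$ is $\lambda_j\big(1+\sum_id(k_i,j)\,a_i^2\big)$, where for each $k$*
$$\sup_{j\ne0,k}|d(k,j)|=o(h^{-2})\qquad\text{as }h\to0 .$$

*Proof.* Write $k=k_i$ and $e=e_k$. The coefficients of $a_i\cos\varphi_i$ in $\zeta$, $\beta$ and $p^{-2}$ are, respectively,
$$e,\qquad\beta_1=\lambda_k^{-2}\nabla e,\qquad\alpha_1=\big(|k|^2\lambda_k^{-2}-h^2\lambda_k^2\big)e .$$
They are bounded as $h\to0$, and so are the first order terms of $B$ and $V$. We find
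$$E_i'=-\operatorname{div}(e\nabla\cdot)-h^2G_0eG_0+(\operatorname{div}\beta_1)G_0+[\beta_1\cdot\nabla,G_0]+\tfrac12\big(\alpha_1G_0+G_0\alpha_1-\lambda_k^2\alpha_1\big).\tag{3.2}$$

*Proof of (i).* The operator $E_i''$ is quadratic in the first order terms and linear in the $\varphi$-averages of the second order terms of $\beta$, $\eta$ and $\mathfrak a$. These averages are bounded:

- $\langle\beta\rangle_\varphi=0$;
- $\langle\mathfrak a\rangle_\varphi=1+\langle V\cdot\nabla B\rangle_\varphi$;
- the average of the second equation in (1.1) expresses the second order part of $\langle\eta\rangle_\varphi$ through first order terms.

So all the functions involved are bounded trigonometric polynomials of bounded degree. Now (i) follows from (2.2), Cauchy's inequalities and equivariance.

*Proof of (ii).* By Lemma 2.2, the linearized water wave system is formally equivalent to $\ddot q+Eq=0$. We look for a solution $q=e^{i\sigma t}(e_j+\dots)$. Second order perturbation theory, whose divisors are nonzero by Lemma 3.1, gives the stated form of $\sigma$, with
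$$2\lambda_j^2\,d(k,j)=(e_j,E_i''e_j)-\frac14\sum_{j'}\sum_\pm\frac{(e_{j'},E_i'e_j)^2}{\lambda_{j'}^2-(\lambda_j\pm\lambda_k)^2}.\tag{3.3}$$
The corresponding $\hat\eta$ has zero mean, by conservation of mass and non-resonance. Applying $\pi_0^\perp$ therefore gives a Floquet solution of $K$.

By (i), the first term of (3.3) contributes $O(1)$ to $d$. In the sum, $|j'|=|j+k'|$ for some $k'\in[k]$.

*Large $j$.* Put $\Delta:=\lambda_{j'}^2-\lambda_j^2-\lambda_k^2$. Then
$$\sum_\pm\frac1{\lambda_{j'}^2-(\lambda_j\pm\lambda_k)^2}=\frac{2\Delta}{\big((\lambda_j+\lambda_{j'})^2-\lambda_k^2\big)\big((\lambda_j-\lambda_{j'})^2-\lambda_k^2\big)} .$$
We have
$$(\lambda^2)'(r)\le2\min(r,1/h),\qquad\lambda'(r)\le\frac{\lambda(r)}r\le1-c\min(1,h^2r^2),\qquad\lambda_k=|k|\big(1-O(h^2)\big).$$
Hence, for $|j|\ge C$,
$$|\Delta|\le C\min(|j|,1/h),\qquad\lambda_k-|\lambda_j-\lambda_{j'}|\ge c\min(1,h^2|j|^2).$$
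With (i) this gives $|d(k,j)|\le C(h^{-1}+h^{-2}|j|^{-1})$. It remains to show that $h^2d(k,j)\to0$ for each fixed $j$.

*Fixed $j$.* As $h\to0$ we have $\lambda(r)\to r$. A divisor in (3.3) can tend to zero only if the triangle with sides $|j|,|k|,|j'|$ is degenerate. This means that $j=tk$ with $t>0$, $t\ne1$, and $j'=|t'|k$ with $t'=t\pm1$. From $\lambda(r)=r-h^2r^3/6+O(h^4)$, the two small divisors are
$$\lambda_{j'}^2-(\lambda_j\pm\lambda_k)^2=\mp h^2|k|^4\,t\,t'^2+O(h^4).$$

In the limit, the five terms of (3.2) contribute to $(e_{j'},E_i'e_j)/(c_k|k|^2)$ the values
$$tt',\qquad0,\qquad-t^2,\qquad t(t+t'),\qquad tt'.$$
Their sum is $3tt'$. The two singular terms of the sum in (3.3) are therefore $\mp9c_k^2\,t\,h^{-2}+o(h^{-2})$, and their leading parts cancel. ∎

**Lemma 3.4 (Twist).** *As $h\to0$,*
$$h^2A\to\operatorname{diag}\Big(\frac{9c_{k_i}^2}{16|k_i|}\Big).$$

*Proof.* Let $i\neq m$. Differentiate the formal solution in $a_i$ at $a_i=0$ and take the harmonic $e^{i\varphi_i}$. This is a Floquet solution, with exponent $\omega_i|_{a_i=0}$, along the formal solution with sites $\mathbb S\setminus\{k_i\}$. Lemma 3.3 gives $A_{im}=\bar\omega_i\,d(k_m,k_i)=o(h^{-2})$.

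For the diagonal entries write $k=k_i$. Let $H_3,H_4$ be the cubic and quartic parts of $H$, and let $f:=\nabla H_3(U_i)$. The solvability condition at order three reads
$$A_{ii}/\bar\omega_i=-2(f,K_0^{-1}f)+(U_i,\nabla H_4(U_i)).$$
The last term is bounded by (2.2), and $H_3\to\frac12\int\eta|\nabla\psi|^2$ on functions of zero mean.

The function $f$ contains only the harmonics $0$ and $2$ of $\varphi_i$, and the nonzero modes $j\in[k]+[k]$. The determinant of (3.1) stays away from zero on all of them except the harmonic $2$ of the mode $2k$, where
$$\lambda_{2k}^2-4\lambda_k^2=-4h^2|k|^4+O(h^4).$$
The component of $f$ there tends to $c_k\big(\frac14\cos2\varphi_i,\,-|k|\sin2\varphi_i\big)e_{2k}$. Inverting (3.1), we get
$$(f,K_0^{-1}f)=-\frac{9c_k^2}{32h^2|k|^2}+o(h^{-2}),$$
which proves the lemma. ∎

For a plane wave, this limit agrees with the expansion of Tadjbakhsh–Keller [TK].

Put $Z_i':=\Omega^{-1}E_i'\Omega^{-1}$ and $Z_i'':=\Omega^{-1}E_i''\Omega^{-1}$. By Lemma 3.3(i) there is $C_*$, independent of $h\le1$, such that for all large $n$
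$$\big\|\mathbf 1_{|D|>n}\big(\tfrac12Z_i''-\tfrac1{16}(Z_i')^2\big)\mathbf 1_{|D|>n}\big\|\le C_*.\tag{3.4}$$
Let $\mathtt D:=C_*+1+\sup_{i,j}|d(k_i,j)|$. By Lemmata 3.3 and 3.4 there is $h_0>0$ such that, for $h\in(0,h_0)\setminus\mathcal N$, the matrix $A$ is invertible and
$$\sqrt\nu\,|\bar\omega|\,\|A^{-1}\|\,\mathtt D\le\tfrac12.\tag{3.5}$$
We fix such an $h$. From now on constants may depend on it.

## 4. Nash–Moser theorem and regular families

Let $\omega:=\bar\omega+\varepsilon^2A\xi$ for $\xi\in\mathcal O$, and define
$$\mathtt{DC}:=\{\xi\in\mathcal O:\ |\omega\cdot\ell|\ge\varepsilon^{9/4}|\ell|^{-\nu}\ \text{ for all }\ell\ne0\}.$$
Each $\ell$ excludes a measure $O(\varepsilon^{1/4}|\ell|^{-\nu-1})$, so $|\mathcal O\setminus\mathtt{DC}|\lesssim\varepsilon^{1/4}$.

Truncate the series of Lemma 3.2 at a degree $\mathtt N\ge4$, to be chosen in Section 8. Since $A$ is invertible, the truncated frequency equals $\omega$ for suitable $a_i=\varepsilon\sqrt{\xi_i}+O(\varepsilon^3)$, which are smooth in $(\varepsilon,\xi)$ and odd in $\varepsilon$. This defines $u^{app}$ and $\beta^{app}$. We set
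$$(u,\beta)=(u^{app},\beta^{app})+\mathbf v,\qquad\mathcal F(\mathbf v):=(F_1,F_2).$$
The unknown $\mathbf v$ has a reversible first component and a second component which is even in $\varphi$.

**Theorem 4.1 (Nash–Moser).** *Given $s_0$, there is $\mathtt N$ such that for small $\varepsilon$ the equation $\mathcal F(\mathbf v)=0$ has a smooth solution with $\|\mathbf v\|_{s_0}\le\varepsilon^2$, for all $\xi$ in a compact set $\mathcal C_\varepsilon\subset\mathtt{DC}$ with $|\mathcal O\setminus\mathcal C_\varepsilon|\le C\varepsilon^c$.*

Theorem 1.1 follows by taking $\pi_0^\perp u$. The rest of the paper proves Theorem 4.1.

Let $\mathbf v$ be smooth in $(\varphi,x)$ and Lipschitz in $\xi$ on a compact subset of $\mathtt{DC}$. From now on $\|\cdot\|_s$ denotes the supremum in $\xi$ plus the Lipschitz constant, both measured in $H^s$. For a seminorm $q$, we let $q_s(Y)$ be the same quantity measured in $\max_{|\gamma|\le s}q(\partial^\gamma\,\cdot)$.

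**Definition 4.2.** A function or operator $Y=Y[\mathbf v]$ is *regular* if there are trigonometric coefficients $Y_k(\xi)$, smooth on $\mathcal O$ and independent of $\varepsilon$ and $\mathbf v$, with the following property. For every seminorm $q$ there is $r$, independent of $\mathtt N$, such that for all $n,s$
$$q_s\Big(Y-\sum_{k<n}\varepsilon^kY_k\Big)\lesssim\varepsilon^n+\varepsilon^{-r}\|\mathbf v\|_{s+r},\qquad\sup_\xi q\big(Y[\mathbf v]-Y[\mathbf v']\big)\lesssim\varepsilon^{-r}\|\mathbf v-\mathbf v'\|_r,$$
whenever $\|\mathbf v\|_r,\|\mathbf v'\|_r\le\varepsilon^{r+3}$ and $\varepsilon$ is small. The threshold for $\varepsilon$ does not depend on $s$. We say that $Y$ has *order $n$* if $Y_k=0$ for $k<n$.

**Lemma 4.3.** *Regularity is preserved by:*

*(i) continuous equivariant multilinear maps, and division by $\varepsilon$ if $Y_0=0$;*

*(ii) equivariant maps which are holomorphic at $Y_0$, if $Y_0$ is translation invariant;*

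*(iii) $\partial_\omega$ and $\partial_\omega^{-1}$;*

*(iv) composition of functions with $X^{\pm1}$.*

*Proof.* We start with (ii). Write $Y=Y^{(n)}+\tilde Y$, where $Y^{(n)}$ is the polynomial part. The Taylor coefficients of $\Theta(Y^{(n)})$ are trigonometric, because the multilinear maps $d^k\Theta(Y_0)$ are equivariant. Next,
$$\Theta(Y)-\Theta(Y^{(n)})=\int_0^1d\Theta(Y^{(n)}+t\tilde Y)[\tilde Y]\,dt .$$

Apply $\partial^\gamma$ with $|\gamma|\le s$, and possibly a difference quotient in $\xi$. By equivariance we get a sum of terms $d^k\Theta[\partial^{\gamma_1}\cdot,\dots,\partial^{\gamma_k}\cdot]$ with $\sum|\gamma_i|\le s$, each containing $\tilde Y$ at least once. We bound them by (2.1). Since $\varepsilon^{-r}\|\mathbf v\|_r\le1$, interpolation gives
$$\prod_i\varepsilon^{-r}\|\mathbf v\|_{r+|\gamma_i|}\lesssim\varepsilon^{-r}\|\mathbf v\|_{r+s},$$
and the first estimate follows. The second is (2.1) with $k=1$.

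Part (i) is proved in the same way. So is (iv), because composition and inversion of diffeomorphisms are smooth maps whose derivatives satisfy tame estimates [Ha, Part II.2].

For (iii), the factors $1/(\omega\cdot\ell)$ are smooth in $(\varepsilon,\xi)$ on the finitely many harmonics of the polynomial part. On the remainder, $\partial_\omega^{-1}$ costs a factor $\varepsilon^{-5}$ and $3\nu+2$ derivatives. It is therefore enough to start from the expansion at order $n+5$. ∎

By Lemmata 2.1 and 4.3, the functions and operators in (2.3) are regular. By Lemma 3.2, $\mathcal F$ is regular of order $\mathtt N$.

We call a linear operator $\mathcal A$ *tame* if there is $\mu$, independent of $\mathtt N$, such that for $\|\mathbf v\|_\mu\le\varepsilon^\mu$ and all $s$
$$\|\mathcal Af\|_s\lesssim\varepsilon^{-\mu}\big(\|f\|_{s+\mu}+(\varepsilon^{-s}+\|\mathbf v\|_{s+\mu})\|f\|_\mu\big).\tag{4.1}$$
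Sums and products of tame operators are tame. Regular operators, $\partial_\omega^{\pm1}$ and composition with $X^{\pm1}$ are tame.

To prove (4.1) at a fixed $\xi$ we use weighted norms. Given $\bar s$, put
$$\rho:=\max\big\{\varepsilon^{-1},\,(\varepsilon^{-r}\|\mathbf v\|_{r+\bar s})^{1/\bar s}\big\},\qquad\|f\|_{s,\rho}:=\sum_{|\gamma|\le s}\rho^{s-|\gamma|}\|\partial^\gamma f\|\simeq\|f\|_{H^s}+\rho^s\|f\|$$
for $s\le\bar s$. Here $r$ is large enough for the finitely many seminorms used below, and it does not depend on $\bar s$. A bound $\|\mathcal Af\|_{s,\rho}\lesssim\|f\|_{s+\mu,\rho}$ with $\bar s=s+\mu$ implies (4.1) at fixed $\xi$, with a larger $\mu$.

**Lemma 4.4.** *Let $\mathcal A\in\Psi^m$ and $S\in\Psi^{1/2}$ be regular, with $S$ symmetric and commuting with $J$. For $\kappa$ in a given finite set and $|t|\le1$,*
$$\|\langle D\rangle^\kappa\mathcal Af\|_{s,\rho}\lesssim\|\langle D\rangle^{\kappa+m}f\|_{s,\rho},\qquad\|\langle D\rangle^\kappa e^{tJS}f\|_{s,\rho}\lesssim\|\langle D\rangle^\kappa f\|_{s,\rho}.$$

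*Proof.* By interpolation, a regular operator satisfies $q(\partial^\gamma\mathcal A)\lesssim\rho^{|\gamma|-1}$ for $1\le|\gamma|\le\bar s$. Leibniz' rule gives the first bound.

The operator $JS$ is skew-symmetric. It generates an orthogonal symplectic flow which preserves $C^\infty$, by the usual energy method (compare [BM, Appendix]). Let $g=e^{tJS}f$. The function $\langle D\rangle^\kappa\partial^\gamma g$ solves the same equation as $g$, with source
$$[\langle D\rangle^\kappa,JS]\,\partial^\gamma g+\sum_{0\ne\gamma'\le\gamma}\binom\gamma{\gamma'}\langle D\rangle^\kappa J(\partial^{\gamma'}S)\,\partial^{\gamma-\gamma'}g .$$
The commutator has order $\kappa-\frac12$. The term with index $\gamma'$ has norm $\lesssim\rho^{|\gamma'|-1}\|\langle D\rangle^\kappa g\|_{H^{|\gamma|-|\gamma'|+1}}$. After multiplication by $\rho^{s-|\gamma|}$, the source is thus $\lesssim\|\langle D\rangle^\kappa g\|_{s,\rho}$. Gronwall's lemma concludes the proof. ∎

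## 5. Approximate inverse

Regard $T:=\varepsilon^{-1}\partial_\varphi u$ and $U:=(U_1,\dots,U_\nu)$ as maps $\mathbb R^\nu\to L^2_x$ depending on $\varphi$. We have $U^*JU=0$. At order zero, $T^*JT=0$ and $T^*JU=\operatorname{diag}(\sqrt{\xi_i}/\bar\omega_i)$.

With $\mathsf F:=(T,U)$, Lemma 4.3 then shows that the projectors
$$P:=\mathsf F(\mathsf F^*J\mathsf F)^{-1}\mathsf F^*J,\qquad P_\perp:=1-P$$
are regular. They satisfy $P^*J=JP$. At order zero, $P$ is the orthogonal projector onto the tangential modes.

We keep the linearized operator in the normal directions, and complete it by artificial oscillators in the tangential ones:
$$\mathcal L_\omega:=P_\perp^*(K-K'')P_\perp+P^*\big(J\partial_\omega+\operatorname{diag}(1,\Omega^2+\varepsilon^2\mathfrak m)\big)P.\tag{5.1}$$
Here $\mathfrak m=\sum_i\mathfrak m_i(\xi)(e_{k_i},\cdot)e_{k_i}$, and the smooth functions $\mathfrak m_i$ are chosen in Section 6.4. The operator $\mathcal L_\omega$ is symmetric and respects reversibility, and $P^*\mathcal L_\omega=\mathcal L_\omega P$.

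**Invertibility assumption.** On smooth even functions, $\mathcal L_\omega$ is bijective and its inverse is tame.

**Proposition 5.1 (Approximate inverse).** *Under this assumption there is $\mu$, independent of $\mathtt N$, with the following property. If $\mathtt N\ge\mu$ and $\|\mathbf v\|_\mu\le\varepsilon^\mu$, there is an operator $\mathbf T$ satisfying (4.1) and*
$$\|(d\mathcal F(\mathbf v)\mathbf T-1)f\|_0\lesssim\varepsilon^{-\mu}\|\mathcal F(\mathbf v)\|_\mu\|f\|_\mu.\tag{5.2}$$
*It maps functions with the parities of $\mathcal F$ to functions with the parities of $\mathbf v$.*

*Proof.* We write $O(\mathcal F)$ for terms which contain $\mathcal F$ as a factor and are built from finitely many products and tame operators. For large $\mu$ they obey the bound in (5.2).

Since $KT=\varepsilon^{-1}\partial_\varphi F_1$, we have for all $\theta(\varphi)\in\mathbb R^\nu$ and all functions $g$
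$$K(T\theta)=JT\partial_\omega\theta+O(\mathcal F),\qquad T^*Kg=\partial_\omega(T^*Jg)+O(\mathcal F).\tag{5.3}$$
The matrix $T^*JT$ has zero average, by integration by parts. Taking $g=T$ therefore gives $T^*JT=O(\mathcal F)$.

*Step 1.* Let $f$ be reversible, so that $T^*f$ is odd in $\varphi$. Define
$$y:=(T^*JU)^{-1}\partial_\omega^{-1}T^*f,\qquad w:=\mathcal L_\omega^{-1}P_\perp^*\big(f-K(Uy)\big),\qquad f':=f-K(Uy+w).$$
Then $Pw=0$, and hence $T^*Jw=0$. By (5.3) and (5.1), $T^*f'=O(\mathcal F)$ and $P_\perp^*f'=O(\mathcal F)$.

The range of $P^*$ is spanned by the columns of $JT$ and $JU$. Applying $T^*$ and $U^*$, we find
$$f'=JTc+O(\mathcal F),\qquad c:=(U^*JT)^{-1}U^*f'.$$
Set $\mathcal Af:=T\partial_\omega^{-1}c+Uy+w$ and $\mathsf cf:=\langle c\rangle_\varphi$. These operators are tame, $\mathcal Af$ is reversible, and
$$K\mathcal Af=f-JT\,\mathsf cf+O(\mathcal F).\tag{5.4}$$

*Step 2.* We remove the term $JT\mathsf cf$ by means of the twist. Put
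$$f_*:=K\partial_\xi u^{app}+\varepsilon^3JTA .$$
At $\mathbf v=0$ this is $\partial_\xi F_1$, so $f_*$ is regular of order $\mathtt N$. For large $\mu$ we get $\mathsf cf_*=O(\varepsilon^4)$, and $\mathsf M:=\varepsilon^3A-\mathsf cf_*$ has an inverse of size $O(\varepsilon^{-3})$. By (5.4),
$$K(\partial_\xi u^{app}-\mathcal Af_*)=-JT\,\mathsf M+O(\mathcal F).$$
Hence $\hat u:=\mathcal Af-(\partial_\xi u^{app}-\mathcal Af_*)\mathsf M^{-1}\mathsf cf$ satisfies $K\hat u=f+O(\mathcal F)$.

*Step 3.* Differentiating the definition of $F_2$ in $x$ shows that
$$d_\beta F_2[DX\,g]=DX\,\partial_\omega g+(DF_2)g .$$
For $f_2$ odd in $\varphi$, put
$$\hat\beta:=DX\,\partial_\omega^{-1}\big[DX^{-1}\big(f_2+dV[\hat u]\circ X\big)\big].$$
The bracket is odd in $\varphi$, so it has zero average. Then $\mathbf T(f,f_2):=(\hat u,\hat\beta)$ has the required properties. ∎

## 6. The linearized operator in the normal directions

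**Proposition 6.1 (Reduction).** *Let $M\in\mathbb N$. The functions $\mathfrak m_i$ can be chosen so that the following holds, if $\|\mathbf v\|_\mu\le\varepsilon^\mu$ for some $\mu=\mu(M)$ and $\varepsilon$ is small. There is an invertible symplectic operator $W$, such that $W$ and $W^*$ satisfy (4.1) at fixed $\xi$, and on even functions*
$$W^*\mathcal L_\omega W=\mathcal K:=J\partial_\omega+\Lambda+R(\varphi).$$
*The operator $\Lambda\in\Psi^{1/2}$ is regular, symmetric, independent of $\varphi$, and commutes with $J$. Its first coefficients satisfy*
$$\Lambda_0=\Omega,\qquad\Lambda_1=0,\qquad\|\Omega^{-1/2}(\partial_{\xi_i}\Lambda_2)\Omega^{-1/2}\|\le\mathtt D.\tag{6.1}$$
*The remainder $R$ is symmetric. With $\hat R(m)$ denoting its Fourier coefficients in $\varphi$, it satisfies*
$$\|\langle D\rangle^M\hat R(m)\|\lesssim\varepsilon^3\langle m\rangle^{-M},\tag{6.2}$$
$$\|\langle D\rangle^M(\partial_\varphi^\gamma R)z\|_{s,\rho}\lesssim\|z\|_{s,\rho}\quad\text{for }|\gamma|\le M,\tag{6.3}$$
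$$\|R(\xi)-R(\xi')\|\lesssim\varepsilon^3|\xi-\xi'|,\qquad\|R[\mathbf v]-R[\mathbf v']\|\lesssim\varepsilon^{-\mu}\|\mathbf v-\mathbf v'\|_\mu.\tag{6.4}$$

The proof takes up this section. Put $M':=2M+2$. A congruence modulo $\Psi^m$ means that the difference is regular in $\Psi^m$. In each case below the difference is a sum of products and commutators, so Lemma 4.3 applies.

### 6.1 Symmetrization of the highest order

On even functions, $\mathcal L_\omega$ differs from $K'+\operatorname{diag}(0,\Omega^2-G_0)$ by an operator which is finite rank in $x$, is built from regular functions, and vanishes at order zero. No derivative $\partial_\omega$ survives in this difference, since $P_\perp^*JP_\perp+P^*JP=J$. We use this expression to extend $\mathcal L_\omega$ to all functions.

Conjugation by $W_0$ preserves the class of finite rank operators built from regular functions. By Lemma 2.2,
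$$W_0^*\mathcal L_\omega W_0=J\partial_\omega+\operatorname{diag}\big(1,\Omega(1+Z)\Omega\big)+\mathcal S,\qquad Z:=\Omega^{-1}(E-G_0)\Omega^{-1}.$$
Here $Z\in\Psi^0$ and the smoothing operator $\mathcal S$ are regular of order one.

Let $Q:=\Omega^{1/2}(1+Z)^{1/4}$ and conjugate by $\operatorname{diag}(Q,(Q^*)^{-1})$. Scalar operators commute up to one order, so we obtain $J\partial_\omega+\mathcal H$ with $\mathcal H_0=\Omega$ and
$$\mathcal H\equiv\mathsf D:=Q^*Q\equiv\Omega^{1/2}(1+Z)^{1/2}\Omega^{1/2}\pmod{\Psi^0}.\tag{6.5}$$

### 6.2 Block-decoupling up to smoothing remainders

Split $\mathcal H=\mathcal H^++\mathcal H^-$ with $\mathcal H^\pm:=\frac12(\mathcal H\mp J\mathcal HJ)$. The first part commutes with $J$. The second anticommutes with $J$, has order one, and lies in $\Psi^0$ by (6.5).

Suppose that $\mathcal H^-\in\Psi^{-k/2}$, and put
$$S:=-\tfrac14\big(\mathcal H^-\mathsf D^{-1}+\mathsf D^{-1}\mathcal H^-\big)\in\Psi^{-(k+1)/2}.$$
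This operator is symmetric and anticommutes with $J$, so $e^S$ is symplectic. Modulo $\Psi^{-(k+1)/2}$, conjugation by $e^S$ replaces $\mathcal H$ with
$$\mathcal H+S\mathsf D+\mathsf DS\equiv\mathcal H^+ .$$
After finitely many steps we have $\mathcal H^-\in\Psi^{-M'-1}$, and (6.5) still holds.

### 6.3 Elimination of the time dependence

Let $S\in\Psi^{1/2}$ be symmetric, commute with $J$, and be regular of order one. With $\operatorname{ad}\mathcal X:=[\mathcal X,JS]$, Taylor's formula gives
$$e^{-JS}\mathcal Xe^{JS}=\sum_{k<n}\frac{\operatorname{ad}^k\mathcal X}{k!}+\int_0^1\frac{(1-t)^{n-1}}{(n-1)!}\,e^{-tJS}(\operatorname{ad}^n\mathcal X)\,e^{tJS}\,dt.\tag{6.6}$$

Take $\mathcal X=J\partial_\omega+\mathcal H^+$ and $n=2M'+2$. We have $\operatorname{ad}(J\partial_\omega)=-\partial_\omega S$. On pseudo-differential operators commuting with $J$, the map $\operatorname{ad}$ gains half a derivative. Thus $\operatorname{ad}^n\mathcal X\in\Psi^{-M'}$, and the finite sum in (6.6) equals
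$$J\partial_\omega-\partial_\omega S+\mathcal P(S),$$
where $\mathcal P(S)$ is symmetric and commutes with $J$. Every term of $\mathcal P(S)-\mathcal H^+$ is a commutator. Hence $\mathcal P(S)\equiv\mathcal H^+$ modulo $\Psi^0$, and
$$S-S'\in\Psi^m\quad\Longrightarrow\quad\mathcal P(S)-\mathcal P(S')\in\Psi^{m-1/2}.$$

Define $S^{(0)}:=0$ and $S^{(k+1)}:=\partial_\omega^{-1}\mathcal P(S^{(k)})$. By induction, $\mathcal P(S^{(k)})-\mathcal P(S^{(k-1)})\in\Psi^{(1-k)/2}$. For $S:=S^{(n)}$ we obtain
$$\mathcal P(S)-\partial_\omega S\equiv\Lambda':=\langle\mathcal P(S^{(n-1)})\rangle_\varphi\pmod{\Psi^{-M'}}.$$

Finally apply (6.6) to $\mathcal H^-$, with $n=2$. Altogether, conjugation by the flow $e^{JS}$ yields
$$J\partial_\omega+\Lambda'+Y+R',\qquad R'=\int_0^1e^{-tJS}\,Y'(t)\,e^{tJS}\,dt.\tag{6.7}$$
Here $Y\in\Psi^{-M'}$ is regular of order one. The operator $Y'(t)$ is a polynomial in $t$ whose coefficients are regular of order three in $\Psi^{-M'}$.

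The expansions of all these operators are invariant under $(\varepsilon,\varphi)\mapsto(-\varepsilon,\varphi+(\pi,\dots,\pi))$. Therefore $\Lambda_1'=0$ and $\langle Y_1\rangle_\varphi=0$.

### 6.4 Normal form at orders $\varepsilon$ and $\varepsilon^2$

Conjugation by $e^{\varepsilon^kJ\Sigma}$, with $\Sigma$ symmetric, changes the coefficient of $\varepsilon^k$ by
$$-\partial_{\bar\omega}\Sigma+\Omega J\Sigma-\Sigma J\Omega .$$
This operation multiplies the matrix entries of $\Sigma$ by $i(-\bar\omega\cdot\ell\pm\Omega_j\pm\Omega_{j'})$. The difference $\Omega_j-\Omega_{j'}$ occurs on the part commuting with $J$, and the sum on the other part.

For trigonometric operators, $\ell$ and $j-j'$ are bounded, so $\Omega_j-\Omega_{j'}\to0$ as $j\to\infty$. By the choice of $h$ and of the $m_i$, the reciprocals of the divisors are then symbols of order at most zero. The only exception is the part with $\ell=0$ which commutes with $J$.

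Two conjugations with $\Sigma\in\Psi^{-M'+1/2}$ thus remove $Y_1$, and then all of the new $Y_2$ except that part, which we add to $\Lambda'$. Call $\Lambda''$ the result. For any given $n$, the second conjugation can also remove the finitely many entries of $\Lambda_2''$ with $|j|\ne|j'|$ and $\min(|j|,|j'|)\le n$.

We arrive at $J\partial_\omega+\Lambda+R$. On even functions, $\Lambda_2$ is the direct sum of the diagonal of $\Lambda_2''$ on $|j|\le n$ and of $\mathbf 1_{|D|>n}\Lambda_2''\mathbf 1_{|D|>n}$.

*Proof of (6.2)–(6.4).* The remainder $R$ is the sum of two terms. One is regular of order three in $\Psi^{-M'+1}$. The other is $R'$ multiplied on both sides by regular operators in $\Psi^0$.

By Duhamel's formula,
$$\partial_{\varphi_i}e^{tJS}=\int_0^te^{(t-t')JS}J(\partial_{\varphi_i}S)\,e^{t'JS}\,dt'.$$
The same formula holds for differences in $\xi$ or in $\mathbf v$. By Lemma 4.4, each such operation costs half a derivative in $x$. Since $M'=2M+2$, the estimates follow. Lemma 4.4 also gives the bounds on $W$ and $W^*$.

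*Proof of (6.1) for the high modes.* By (6.5) we have $\Lambda''\equiv\langle\mathsf D\rangle_\varphi$ modulo $\Psi^0$. Expanding the square root,
$$\Omega^{-1/2}\Lambda_2''\,\Omega^{-1/2}=\sum_i\xi_i\big(\tfrac12Z_i''-\tfrac1{16}(Z_i')^2\big)+\text{a smooth function of $\xi$ in }\Psi^{-1/2}.$$
For $n$ large, (3.4) bounds the high block in (6.1) by $C_*+1\le\mathtt D$.

*Proof of (6.1) for the diagonal.* The exponent of the mode $j$ of $\mathcal L_\omega$ is $\Omega_j+\varepsilon^2(e_j,\Lambda_2e_j)$. Indeed $W^*(\mathcal L_\omega+i\sigma J)W=\mathcal K+i\sigma J$, and the coefficients of $W$ preserve trigonometric polynomials. We now compute this exponent directly, modulo $\varepsilon^3$.

Let $j\notin\mathbb S$, and let $w$ be the Floquet solution of $K$ for the mode $j$, with exponent $\sigma$. By (5.3), $(\partial_\omega+i\sigma)(T^*Jw)=0$. Non-resonance gives $T^*Jw=0$, and so $Pw=T\theta$ for some $\theta$. The function
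$$(K+i\sigma J)T\theta=JT(\partial_\omega+i\sigma)\theta$$
is annihilated by $P_\perp^*$. Hence $P_\perp w$ is a Floquet solution of $\mathcal L_\omega$ with the same exponent. By Lemma 3.3,
$$(e_j,\Lambda_2e_j)=\Omega_j\sum_id(k_i,j)\,\xi_i\qquad(j\ne0).$$
For $j=0$ this entry vanishes, because the zero mode is decoupled in $K$.

Finally let $j=k_i$. The term $\mathfrak m$ in (5.1) shifts this exponent by $\varepsilon^2\mathfrak m_i/(2m_i)$. We choose $\mathfrak m_i(\xi)$ so that $(e_{k_i},\Lambda_2e_{k_i})=0$.

Thus the diagonal block in (6.1) is also bounded by $\mathtt D$, and Proposition 6.1 is proved. ∎

## 7. Multiscale analysis and invertibility of $\mathcal L_\omega$

Fix, in this order,
$$C_0:=11\nu+6,\qquad\chi:=C_0+3,\qquad\tau:=\chi(\nu+4)+12\nu,\qquad\tau_1:=\tau+\nu,$$
$$b:=2\chi(\tau_1+\nu)+1,\qquad M:=\chi(2\tau+b+1)+\nu+1 .$$
The scales are
$$L_0:=\varepsilon^{-1/(5\nu)},\qquad L_{k+1}:=L_k^\chi .$$

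We work with complex valued even functions, expanded in Fourier series in $\varphi$. The operator $\Lambda$ is self-adjoint on $H_x^{1/2}$, and $\Lambda\ge c\langle D\rangle^{1/2}$. Put
$$\mathcal D(\sigma):=i\sigma J+\Lambda .$$
Let $\mathcal K_L(\sigma)$ be the self-adjoint operator with entries
$$\mathcal D(\sigma+\omega\cdot\ell)\,\delta_{\ell\ell'}+\hat R(\ell-\ell'),\qquad|\ell|,|\ell'|\le L .$$
We write $\operatorname{gap}(\cdot)$ for the distance from $0$ to the spectrum.

**Definition 7.1.** Let $\theta\in[1,2]$. A parameter $\xi$ is *$\theta$-non-resonant at the scale $L$* if
$$\operatorname{gap}\mathcal K_L(\omega\cdot\ell)\ge\theta L^{-\tau}\quad\text{and}\quad\operatorname{gap}\mathcal D(\omega\cdot\ell)\ge\theta L^{-\tau}\qquad\text{for }|\ell|\le8L^\chi,\tag{7.1}$$
$$\big|\{|\sigma|\le3L:\ \operatorname{gap}\mathcal K_L(\sigma)<2\theta L^{-\tau}\}\big|\le L^{C_0-\tau}.\tag{7.2}$$

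These conditions are closed in $\xi$, and they become stronger as $\theta$ grows.

### 7.1 Decay of the Green's functions

**Lemma 7.2 (Multiscale step).** *Let $\xi\in\mathtt{DC}$ satisfy (7.2) with $\theta=1$ at every scale $L_k$, and let $\varepsilon$ be small. Then for every scale $L=L_k$ and every $\sigma\in\mathbb R$,*
$$\operatorname{gap}\mathcal K_L(\sigma)\ge L^{-\tau}\quad\Longrightarrow\quad\big\|\mathbf 1_{\ell=0}\,\mathcal K_L(\sigma)^{-1}\mathbf 1_{|\ell|>L/2}\big\|\le L^{-b}.\tag{7.3}$$

*Proof.* We prove (7.3) at the scale $L_+:=L_k$, assuming it at the scale $L_{k-1}$ when $k\ge1$. Put $L:=L_+^{1/\chi}$. This number is large when $\varepsilon$ is small.

*Truncation.* Let $\Pi:=\mathbf 1_{\Lambda\le L}$. Define $R^\flat$ by the coefficients $\Pi\hat R(m)\Pi$ for $|m|\le L/2$, and zero otherwise. Let $\mathcal K^\flat$ be the corresponding operator.

By (6.2), $\|R-R^\flat\|\lesssim L^{\nu-M}$. On any box where the gap is at least $L_+^{-\tau}$, replacing $R$ by $R^\flat$ therefore changes the inverse by at most $L_+^{-b-1}$.

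The operator $\mathcal K^\flat$ commutes with $\Pi$ and is diagonal in $\ell$ on $\ker\Pi$. So it suffices to take $f=\Pi f$ of norm one, supported in $|\ell|>L_+/2$, and to show that $z:=\mathcal K^\flat_{L_+}(\sigma)^{-1}f$ satisfies $\|z_0\|\le\frac12L_+^{-b}$. Note that $z=\Pi z$ and $\|z\|\le2L_+^\tau$.

*Few bad sites.* We claim that, with at most $L^{C_0}$ exceptions, every site $|\ell|\le L_+/4$ satisfies
$$\|z_\ell\|\le\tfrac12\max_{|\ell'-\ell|\le2L}\|z_{\ell'}\|.\tag{7.4}$$
Write $\sigma_\ell:=\sigma+\omega\cdot\ell$. For distinct sites these numbers differ by at least $\varepsilon^{9/4}L_+^{-\nu}$.

Let $k=0$. Call $\ell$ bad if $\mathcal D(\sigma_\ell)$ has an eigenvalue of modulus less than $\varepsilon^{5/2}$ on the range of $\Pi$. Since $\varepsilon^{9/4}L_0^{-\nu}>2\varepsilon^{5/2}$, each element of a joint eigenbasis of $\Lambda$ and $iJ$ produces at most one bad site. So there are at most $\operatorname{rank}\Pi\lesssim L^4$ bad sites. At the other sites (7.4) holds, because $\sum_m\|\hat R(m)\|\lesssim\varepsilon^3$.

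Let $k\ge1$. Call $\ell$ bad if $|\sigma_\ell|\le2L$ and $\operatorname{gap}\mathcal K_L(\sigma_\ell)<L^{-\tau}$. The intervals of radius $L^{-\tau}$ about the bad $\sigma_\ell$ are disjoint and lie in the set in (7.2). So there are at most $L^{C_0}$ bad sites. Now let $\ell$ be a site which is not bad.

- If $|\sigma_\ell|>2L$, then $\operatorname{gap}\mathcal D(\sigma_\ell)\ge L$ on the range of $\Pi$, and (7.4) follows.
- Otherwise, restrict the equation to the box $|\ell'-\ell|\le L$. The boundary term is supported in $|\ell'-\ell|>L/2$, and its norm is $\lesssim L^{\nu/2}\max_{|\ell'-\ell|\le2L}\|z_{\ell'}\|$. Then (7.3) at the scale $L$ gives (7.4).

*Conclusion.* Since $L_+=L^{C_0+3}$, there is an interval $[n-3L^2,n+3L^2]\subset[0,L_+/4]$ which contains $|\ell|$ for no bad site $\ell$. Iterating (7.4) $\lfloor L\rfloor$ times gives
$$\|z_\ell\|\lesssim2^{-L}L_+^\tau\qquad\text{for }\big||\ell|-n\big|\le L .$$
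Only these sites occur on the right hand side of
$$\mathcal K^\flat_{L_+}(\sigma)\big(\mathbf 1_{|\ell|\le n}z\big)=[R^\flat,\mathbf 1_{|\ell|\le n}]\,z .$$
Hence $\|z_0\|\lesssim2^{-L}L_+^{2\tau+\nu}$, which is less than $\frac12L_+^{-b}$. ∎

### 7.2 Tame estimates for the inverse

**Proposition 7.3 (Invertibility).** *The invertibility assumption holds on any compact set of $\xi\in\mathtt{DC}$ which are $1$-non-resonant at every scale $L_k$.*

*Proof.* Fix $\xi$. Put $w_\ell:=L_0+|\ell|$, and let $\mathcal H^s$ be the space with norm $|z|_s^2:=\sum_\ell w_\ell^{2s}\|z_\ell\|^2$. Since $\rho\ge L_0$, we have $|z|_s\lesssim\|z\|_{s,\rho}$.

*Step 1: a parametrix.* Let $L(\ell)$ be the smallest scale $L$ with $|\ell|\le8L^\chi$. Then $L(\ell)\le\max(L_0,|\ell|/8)$. Let $\mathcal K_{B}$ be the restriction of $\mathcal K$ to the box $B=B(\ell)$ of center $\ell$ and radius $L(\ell)$. It is a translate of $\mathcal K_{L(\ell)}(\omega\cdot\ell)$. Define
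$$(\mathcal Qf)_\ell:=\big(\mathcal K_{B}^{-1}\mathbf 1_Bf\big)_\ell,\qquad(\mathcal Ez)_\ell:=\big(\mathcal K_B^{-1}\mathbf 1_BR\,\mathbf 1_{B^c}z\big)_\ell .$$
Then $\mathcal Q\mathcal K=1+\mathcal E$. By (7.1),
$$|\mathcal Qf|_s\lesssim|f|_{s+\tau_1},\qquad\|\mathcal D(\omega\cdot\ell)^{-1}\|\le w_\ell^\tau.\tag{7.5}$$

The entry $\mathcal E_{\ell\ell'}$ vanishes unless $|\ell-\ell'|>L=L(\ell)$. By (7.3) and (6.2),
$$\|\mathcal E_{\ell\ell'}\|\lesssim\begin{cases}L^{-b}+L^{\tau_1-M}&\text{if }|\ell-\ell'|\le2L,\\ L^{\tau_1}|\ell-\ell'|^{-M}&\text{otherwise}.\end{cases}$$
In both cases it is $\lesssim|\ell-\ell'|^{-b}$. On these entries $w_\ell,w_{\ell'}\lesssim|\ell-\ell'|^\chi$, and so
$$\|\mathcal E_{\ell\ell'}\|\lesssim L_0^{-1}(w_\ell w_{\ell'})^{-\tau_1-\nu}.\tag{7.6}$$
In particular $\mathcal E:\mathcal H^{-\tau_1}\to\mathcal H^{\tau_1}$ has norm at most $1/2$, and $\mathcal K$ is injective.

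For smooth $f$, the symmetry of $\mathcal K$ shows that
$$z:=\mathcal Q^*(1+\mathcal E^*)^{-1}f\in\mathcal H^{-\tau_1}$$
solves $\mathcal Kz=f$ in the sense of distributions. The equation gives $z_\ell\in H_x^{1/2}$, so $z=\mathcal Qf-\mathcal Ez$. Thus $|z|_{\tau_1}\lesssim|f|_{2\tau_1}$.

*Step 2: norms defined by $\Lambda$.* By Lemma 4.4, $\|\Lambda^{2k}g\|_{s,\rho}\lesssim\|g\|_{s+k,\rho}$.

Conversely, let $g$ depend on $x$ only. We have $\|g\|_{H^1}\lesssim\|\Lambda^2g\|$. Apply this to $\partial_x^\gamma g$ and commute with $\Lambda^2$. This gives
$$\|g\|_{s+1,\rho}\lesssim\|\Lambda^2g\|_{s,\rho}+\rho\|g\|_{s,\rho}.$$
By iteration and the spectral theorem, $\|g\|_{s,\rho}\lesssim\|\Lambda^{2s}g\|+\rho^s\|g\|$. Hence, for functions of $(\varphi,x)$,
$$\|z\|_{s,\rho}\lesssim|z|_s+\|\Lambda^{2s}z\|+\rho^s\|z\|,\tag{7.7}$$
and $z\in H^s$ whenever the right hand side is finite.

*Step 3: regularity in $x$.* The operator $\Lambda$ commutes with $\mathcal D$. By (7.5),
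$$\|\Lambda^{2s}z\|\le|\Lambda^{2s}(f-Rz)|_\tau.\tag{7.8}$$
Take $s=\tau$. By (6.2), $\Lambda^{2\tau}R$ is bounded on $\mathcal H^\tau$. Then (7.7) gives $\|z\|_{\tau,\rho}\lesssim\|f\|_{\tau+2\tau_1,\rho}$.

Now assume $z\in H^s$ with $s\ge\tau$. By (7.8) and (6.3),
$$\|\Lambda^{2s+2}z\|\lesssim\|f\|_{s+1+\tau,\rho}+\|\Lambda^{2\tau+2}Rz\|_{s,\rho}\lesssim\|f\|_{s+1+\tau,\rho}+\|z\|_{s,\rho}.$$

*Step 4: regularity in $\varphi$.* We claim that $|\mathcal Ez|_{s+1}\lesssim\|z\|_{s,\rho}$.

If $|\ell|<8L_0$ or $|\ell'|>|\ell|/2$, then $w_\ell\lesssim w_{\ell'}$. These entries are controlled by (7.6).

For the other entries, apply (6.3) to a function $g$ of $x$ alone. This gives
$$\|\hat R(m)g\|\lesssim\langle m\rangle^{-s-M}\|g\|_{s,\rho}.$$
Every point of $B(\ell)$ is at distance at least $3|\ell|/8$ from $\ell'$. Therefore
$$\|\mathcal E_{\ell\ell'}z_{\ell'}\|\lesssim|\ell|^{\tau_1-s-M}\|z\|_{s,\rho}.$$
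Summing over $\ell'$ and $\ell$ proves the claim, because $M\ge\tau_1+2\nu+1$.

*Conclusion.* Steps 3 and 4 and (7.7) give
$$\|z\|_{s+1,\rho}\lesssim\|f\|_{s+1+\tau_1,\rho}+\|z\|_{s,\rho}+\rho^{s+1}\|z\|.$$
By induction, $z$ is smooth and $\|z\|_{s,\rho}\lesssim\|f\|_{s+2\tau_1,\rho}$ for $s\ge\tau$.

So $\mathcal L_\omega^{-1}=W\mathcal K^{-1}W^*$ satisfies (4.1) at fixed $\xi$. The Lipschitz part of (4.1) follows from the resolvent identity, since $\mathcal L_\omega-J\partial_\omega$ is regular. ∎

### 7.3 Measure estimates

**Lemma 7.4.** *Let $\mathbf v$ be as in Proposition 6.1, and let $L=L_k$. The set of $\xi$ in the domain of $\mathbf v$ which are not $2$-non-resonant at the scale $L$ has measure $\lesssim L^{-1}$.*

*Proof.* Let $\omega,\omega'$ lie on the same ray from the origin, with $t:=1/|\omega|>t':=1/|\omega'|$. Then
$$t'\varepsilon^2|\xi-\xi'|\le\|A^{-1}\|\,|\omega|\,(t-t').$$
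By (6.1), (6.4) and (3.5), we obtain the inequality of quadratic forms
$$t(\Lambda+R)(\xi)-t'(\Lambda+R)(\xi')\ \ge\ (t-t')\big(1-\sqrt\nu\,\mathtt D\,\|A^{-1}\|\,|\bar\omega|-C\varepsilon\big)\Omega\ \ge\ c\,(t-t').$$
The same inequality holds without $R$.

The vector $t\omega$ is constant on the ray. By the min-max principle, for fixed $\sigma$ every eigenvalue of $t\,\mathcal K_L(\sigma/t)$ increases with $t$ at rate at least $c$.

Since $\Lambda\ge c\langle D\rangle^{1/2}$, only the first $CL^\nu(L+|\sigma|)^4$ eigenvalues can be less than $1$. Hence the gap is less than $4L^{-\tau}$ only on a set of $t$ of measure $\lesssim L^{\nu-\tau}(L+|\sigma|)^4$. The same holds for $\mathcal D$.

We now integrate over the rays. The vector $\omega$ ranges over a set of diameter $O(\varepsilon^2)$, so passing to the measure in $\xi$ costs a factor $\varepsilon^{-2}\le L^{10\nu}$.

In (7.1) the value $\sigma=t\omega\cdot\ell$ is constant on each ray. Summing over $\ell$, we see that (7.1) fails on a set of measure
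$$\lesssim L^{10\nu}\,L^{\chi\nu}\,L^{\nu+4\chi-\tau}\le L^{-1}.$$

The integral over $\xi$ of the left hand side of (7.2) is $\lesssim L^{11\nu+5-\tau}$. By Chebyshev's inequality, (7.2) fails on a set of measure $\lesssim L^{-1}$. ∎

## 8. The Nash–Moser iteration

We now prove Theorem 4.1. Choose $\mu\ge s_0+2$ so large that Sections 5–7 apply when $\|\mathbf v\|_\mu\le\varepsilon^\mu$, and that
$$\|\mathcal F(\mathbf v)\|_s\lesssim\varepsilon^{\mathtt N}+\varepsilon^{-\mu}\|\mathbf v\|_{s+\mu},\tag{8.1}$$
$$\|d\mathcal F(\mathbf v)\mathbf h\|_0\lesssim\|\mathbf h\|_\mu,\qquad\|\mathcal F(\mathbf v+\mathbf h)-\mathcal F(\mathbf v)-d\mathcal F(\mathbf v)\mathbf h\|_0\lesssim\|\mathbf h\|_\mu^2\tag{8.2}$$
for $\|\mathbf h\|_\mu\le\varepsilon$. Estimate (8.1) holds because $\mathcal F$ is regular of order $\mathtt N$. Estimate (8.2) follows from (2.1) and the smoothness of composition.

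The number $\mu$ does not depend on $\mathtt N$, and we take $\mathtt N:=27\mu$.

Let $N_n:=\varepsilon^{-2(3/2)^n}$, and let $\Pi_n$ be the projector onto the Fourier modes $|\ell|+|j|\le N_n$. Start from $\mathbf v_0:=0$ on $\mathcal C_{-1}:=\mathtt{DC}$.

Given $\mathbf v_n$ on $\mathcal C_{n-1}$, let $\mathcal C_n$ be the compact set of $\xi\in\mathcal C_{n-1}$ which are $(1+2^{-n})$-non-resonant at every scale, for the operator $\mathcal K[\mathbf v_n]$. On $\mathcal C_n$, Propositions 7.3 and 5.1 provide an approximate inverse $\mathbf T_n$.With $\mathcal F_n:=\mathcal F(\mathbf v_n)$, define
$$\mathbf v_{n+1}:=\mathbf v_n+\mathbf h_n,\qquad\mathbf h_n:=-\Pi_n\mathbf T_n\mathcal F_n .$$

**Lemma 8.1.** *For small $\varepsilon$ the iteration is defined for all $n$, and*
$$\|\mathbf v_n\|_{2\mu}\le\varepsilon^\mu,\qquad\delta_n:=\|\mathcal F_n\|_0\le N_n^{-13\mu},\qquad\|\mathbf h_n\|_{2\mu}\le N_n^{-8\mu}.\tag{8.3}$$
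*Moreover $\sum_n\|\mathbf h_n\|_s<\infty$ for every $s$.*

*Proof.* For $n=0$ the first two bounds follow from (8.1). Assume them up to the index $n$.

Put $B_n(s):=\varepsilon^{-s}+\|\mathbf v_n\|_s$. By (8.1) and (4.1),
$$\|\mathcal F_n\|_s+\|\mathbf T_n\mathcal F_n\|_s\lesssim N_n^\mu B_n(s+2\mu).$$
Hence $B_{n+1}(s)\le C_sN_n^{3\mu}B_n(s)$ for $s\ge2\mu$. Since $\prod_{k<n}N_k\le N_n^2$ and $\varepsilon^{-s}\le N_n^{s/2}$, we get
$$B_n(s)\le C_s'\,N_n^{7\mu+s/2}.$$

Let $\Pi_n^\perp:=1-\Pi_n$. Taking $s$ large, we deduce that for every $a>0$
$$\|\Pi_n^\perp\mathcal F_n\|_{2\mu}+\|\Pi_n^\perp\mathbf T_n\mathcal F_n\|_\mu\le C_aN_n^{-a}.$$
It follows that
$$\|\mathcal F_n\|_{2\mu}\lesssim N_n^{2\mu}\delta_n+C_aN_n^{-a},\qquad\|\mathbf h_n\|_\mu\lesssim N_n^{3\mu}\delta_n+C_aN_n^{-a}.\tag{8.4}$$
This proves the third bound in (8.3) at the index $n$. By summation, it also proves the first bound at the index $n+1$.

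Next, by (8.2),
$$\mathcal F_{n+1}=\big(1-d\mathcal F(\mathbf v_n)\mathbf T_n\big)\mathcal F_n+d\mathcal F(\mathbf v_n)\Pi_n^\perp\mathbf T_n\mathcal F_n+O(\|\mathbf h_n\|_\mu^2).$$
Using (5.2) and (8.4), we obtain
$$\delta_{n+1}\le CN_n^{6\mu}\delta_n^2+C_aN_n^{-a}\qquad\text{for every }a.\tag{8.5}$$
With $a=20\mu$ this gives $\delta_{n+1}\le CN_n^{-20\mu}\le N_{n+1}^{-13\mu}$, which closes the induction.

Finally, suppose that $\delta_n=O(N_n^{-a})$ for some $a\ge13\mu$. Then (8.5) gives the same bound with the exponent $a+(a-12\mu)/3$. So $\delta_n=O(N_n^{-a})$ for every $a$. Since $\|\mathbf h_n\|_s\lesssim N_n^s\|\mathbf h_n\|_\mu$, the last assertion follows from (8.4). ∎

On $\mathcal C_\varepsilon:=\bigcap_n\mathcal C_n$, the sequence $\mathbf v_n$ converges in $C^\infty$ to a zero $\mathbf v$ of $\mathcal F$ with $\|\mathbf v\|_{s_0}\le\varepsilon^2$. It remains to estimate the measure of this set.

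By Lemma 7.4, $|\mathcal O\setminus\mathcal C_0|\lesssim\varepsilon^{1/4}+L_0^{-1}$. By (8.3), (6.4) and the regularity of $\Lambda$,
$$\big\|(\Lambda[\mathbf v_{n+1}]-\Lambda[\mathbf v_n])\langle D\rangle^{-1/2}\big\|+\big\|R[\mathbf v_{n+1}]-R[\mathbf v_n]\big\|\le N_n^{-1}.$$

Let $z$ be a unit eigenvector of $\mathcal K_L(\sigma)$ or of $\mathcal D(\sigma)$, with eigenvalue in $[-1,1]$. Then $\|\langle D\rangle^{1/2}z\|\lesssim L+|\sigma|$. So from step $n$ to step $n+1$, each gap in Definition 7.1, when it is less than $1$, changes by at most $CL^\chi N_n^{-1}$.

If $L\le N_n^{1/(4\tau)}$, this change is less than $2^{-n-1}L^{-\tau}$. At such scales, the conditions defining $\mathcal C_{n+1}$ follow from those defining $\mathcal C_n$. At the other scales we apply Lemma 7.4 to $\mathbf v_{n+1}$, and get
$$|\mathcal C_n\setminus\mathcal C_{n+1}|\lesssim N_n^{-1/(4\tau)}.$$
Summing over $n$ gives $|\mathcal O\setminus\mathcal C_\varepsilon|\lesssim\varepsilon^{1/(2\tau)}$. This proves Theorem 4.1, and with it Theorem 1.1. ∎

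## References

[AB] Alazard T., Baldi P. Gravity capillary standing water waves. *Arch. Ration. Mech. Anal.* 217, 2015.

[BBHM] Baldi P., Berti M., Haus E., Montalto R. Time quasi-periodic gravity water waves in finite depth. *Invent. Math.* 214, 2018.

[BGMR] Bambusi D., Grébert B., Maspero A., Robert D. Growth of Sobolev norms for abstract linear Schrödinger equations. *J. Eur. Math. Soc.* 23, 2021.

[Be] Beals R. Characterization of pseudodifferential operators and applications. *Duke Math. J.* 44, 1977.

[BB1] Berti M., Bolle P. Quasi-periodic solutions with Sobolev regularity of NLS on $\mathbb T^d$ with a multiplicative potential. *J. Eur. Math. Soc.* 15, 2013.

[BB2] Berti M., Bolle P. A Nash–Moser approach to KAM theory. *Fields Inst. Commun.* 75, 2015.

[BFM] Berti M., Franzoi L., Maspero A. Traveling quasi-periodic water waves with constant vorticity. *Arch. Ration. Mech. Anal.* 240, 2021.

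[BM] Berti M., Montalto R. Quasi-periodic standing wave solutions of gravity-capillary water waves. *Mem. Amer. Math. Soc.* 263, 2020.

[Bo] Bourgain J. *Green's function estimates for lattice Schrödinger operators and applications.* Princeton University Press, 2005.

[CN] Craig W., Nicholls D. Traveling two and three dimensional capillary gravity water waves. *SIAM J. Math. Anal.* 32, 2000.

[CS] Craig W., Sulem C. Numerical simulation of gravity waves. *J. Comput. Phys.* 108, 1993.

[FG] Feola R., Giuliani F. Quasi-periodic traveling waves on an infinitely deep perfect fluid under gravity. *Mem. Amer. Math. Soc.* 295, 2024.

[FMT] Feola R., Montalto R., Terracina S. Time quasi-periodic three-dimensional traveling gravity water waves. arXiv:2509.10318, 2025.

[FS] Fröhlich J., Spencer T. Absence of diffusion in the Anderson tight binding model for large disorder or low energy. *Comm. Math. Phys.* 88, 1983.

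[Gr] Gramsch B. Relative Inversion in der Störungstheorie von Operatoren und Ψ-Algebren. *Math. Ann.* 269, 1984.

[Ha] Hamilton R. The inverse function theorem of Nash and Moser. *Bull. Amer. Math. Soc.* 7, 1982.

[IP] Iooss G., Plotnikov P. Small divisor problem in the theory of three-dimensional water gravity waves. *Mem. Amer. Math. Soc.* 200, 2009.

[IPT] Iooss G., Plotnikov P., Toland J. Standing waves on an infinitely deep perfect fluid under gravity. *Arch. Ration. Mech. Anal.* 177, 2005.

[KP] Kappeler T., Pöschel J. *KdV & KAM.* Springer, 2003.

[La] Lannes D. *The water waves problem.* Mathematical Surveys and Monographs 188, 2013.

[PT] Plotnikov P., Toland J. Nash–Moser theory for standing water waves. *Arch. Ration. Mech. Anal.* 159, 2001.

[RT] Ruzhansky M., Turunen V. *Pseudo-differential operators and symmetries.* Birkhäuser, 2010.

[RW] Rycroft C., Wilkening J. Computation of three-dimensional standing water waves. *J. Comput. Phys.* 255, 2013.

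[TK] Tadjbakhsh I., Keller J. Standing surface waves of finite amplitude. *J. Fluid Mech.* 8, 1960.

[VK] Verma G., Keller J. Three-dimensional standing surface waves of finite amplitude. *Phys. Fluids* 5, 1962.

[Za] Zakharov V. Stability of periodic waves of finite amplitude on the surface of a deep fluid. *J. Appl. Mech. Tech. Phys.* 9, 1968.

[Ze] Zehnder E. Generalized implicit function theorems with applications to some small divisor problems, I. *Comm. Pure Appl. Math.* 28, 1975.
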